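# Sparse Resultants and Ulrich Bundles of Rank Depending Only on the Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n$ we find an integer $r$ such that every smooth complex projective $n$-fold has an Ulrich bundle of rank $r$ for every sufficiently ample polarization. The $r$-th power of the Chow form is then a determinant of linear forms. The threshold is also uniform: if $L$ is very ample and $L-K_X$ is nef, then $dL$ works for all $d$ beyond a bound depending only on $n$. The same construction gives a Sylvester matrix whose determinant is exactly a power of any unmixed sparse resultant, with an exponent depending only on the normal fan of the Newton polytope. For hybrid Sylvester–Bézout matrices the exponent depends only on $n$. This extends Khetan's formulas, up to that power, to any number of variables. No such bound holds for mixed systems.

## 1. Introduction

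Fix a finite set $A\subset\mathbb Z^n$ that affinely generates $\mathbb Z^n$. Let $Q$ be its convex hull and put $\operatorname{Vol}(Q)=n!\operatorname{vol}(Q)$. Consider the generic system

$$f_i=\sum_{\alpha\in A}C_{i\alpha}x^\alpha,\qquad i=0,\dots,n.$$

Its resultant $\operatorname{Res}_A$ is the irreducible polynomial in the $C_{i\alpha}$ that vanishes when the system has a root in the torus. It has degree $\operatorname{Vol}(Q)$ in each $f_i$ [GKZ]. We work over $\mathbb C$ and ignore nonzero constant factors.

For $n=1$, Sylvester and Bézout wrote $\operatorname{Res}_A$ as a determinant. Khetan did so for $n=2$ and $n=3$, using hybrid matrices [K1, K2]. He expected that from $n=4$ on one would have to accept a multiple of the resultant, and Macaulay-type formulas do carry an extraneous minor [D]. We show that the multiple can be a controlled power of the resultant itself.

Let $\eta_1,\dots,\eta_s$ be the primitive inner facet normals of $Q$. The hyperplanes $\langle\theta,\eta_i\rangle\in\mathbb Z$ cut $\mathbb R^n/\mathbb Z^n$ into chambers of rational volume. Let $N(Q)$ be the least common denominator of these volumes. It depends only on the normal fan.

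**Theorem 1.1.**

(a) *Let $r=n!\lceil n/2\rceil^n$. Then $\operatorname{Res}_A^r$ is the determinant of a matrix of size at most $(n+1)r\operatorname{Vol}(Q)$ whose entries are linear forms in the minors of $(C_{i\alpha})$.*

(b) *There is an integer $s(n)$ with the following property. For $r=s(n)N(Q)$, the power $\operatorname{Res}_A^r$ is the determinant of a Sylvester matrix of size $(n+1)r\operatorname{Vol}(Q)$, each of whose columns is linear in the coefficients of a single $f_i$. It is also the determinant of a Bézout matrix of size $r\operatorname{Vol}(Q)$, whose entries are linear in the maximal minors of $(C_{i\alpha})$.*

**Example 1.2.** Let $e$ be the least common multiple of the nonzero $n\times n$ minors of $(\eta_i)$. The chambers have vertices in $\frac1e\mathbb Z^n$, so $N(Q)$ divides $n!\,e^n$. In particular, one exponent serves for all polytopes cut out by bounds on the $u_i$ and the $u_i-u_j$, however large their volume.

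Formulas as in (b) come from Ulrich sheaves. Eisenbud and Schreyer asked whether every embedded variety has one, and what the smallest rank is [ES]. Anghel recently found smooth surfaces that have none [A1], and Lopez extended this to higher dimension [Lo]. For large multiples of a polarization, Coskun and Huizenga constructed Ulrich bundles of rank two on every smooth surface [CH]. In higher dimension, Pine obtained weakly Ulrich bundles for large multiples [P]. Our main theorem gives Ulrich bundles in every dimension, with a rank that does not depend on the variety.

**Theorem 1.3.** *For every $n$ there is an integer $r(n)$ with the following property. Every smooth projective $n$-fold $X$ has a divisor $H_0$ such that, whenever $H-H_0$ is nef, $H$ is very ample and $(X,H)$ has an Ulrich bundle of rank $r(n)$.*

This follows from a statement in which the threshold is uniform as well.

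**Theorem 1.4.** *For all $n,m\ge1$ there are integers $k$ and $r$ with the following property. Let $X$ be a smooth projective $n$-fold, $L$ a very ample divisor and $D$ a divisor. Suppose that $mL-K_X$ and $mL\pm D$ are nef. Then $H=kL+D$ is very ample, and $(X,H)$ has an Ulrich bundle of rank $r$. In particular, $(X,dL)$ has an Ulrich bundle of rank $r$ for every $d\ge k^2$.*

With $m=1$, this covers every very ample divisor on a Fano or Calabi–Yau manifold, and every very ample pluricanonical divisor. It also covers $L=K_X+(n+2)L'$ for any $X$ and any very ample $L'$.

Some hypothesis relating $L$ to $K_X$ is needed. An Ulrich bundle on a surface forces $H^2\ge K_X^2-8\chi(\mathcal O_X)$, and Anghel's examples violate this by arbitrarily large factors [A1, A2]. The dependence on $n$ is also needed, since $n!$ must divide $r(n)$ [ES, §5].

Like [ES2, Be, IMW, P], we use line bundles on $(\mathbb P^1)^n$ and the symmetrization map to $\mathbb P^n$. Theorem 1.1(a) is Pine's construction with the toric Frobenius in place of the Frobenius of characteristic $p$. The only addition is that a map of bounded degree suffices. The new ingredient in the other results is Theorem 3.1, a maximal rank statement for extensions whose size is independent of the variety.

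Section 2 recalls the facts we need about toric varieties, and Section 3 states the construction. Sections 4 and 5 apply it to resultants and to smooth varieties. Section 6 proves the maximal rank statement, and Section 7 lists what remains open. The case $n=1$ is classical, so we assume $n\ge2$.

## 2. Toric Varieties and Ulrich Sheaves

Let $X$ be a projective variety of dimension $n$, and let $H$ be ample and globally generated. A sheaf $\mathcal F$ of positive rank is *Ulrich* if $H^\bullet(\mathcal F(-jH))=0$ for $1\le j\le n$. Equivalently, its direct image is trivial under any finite map to $\mathbb P^n$ given by sections of $H$ [ES, Proposition 2.1].

Let $X_Q$ be the normal toric variety of $Q$, with ample divisor $L$. The monomials in $A$ give a finite birational map onto the variety whose Chow form is $\operatorname{Res}_A$.

**Lemma 2.1.** *Let $\mathcal F$ be a sheaf of rank $r>0$ on $X_Q$.*

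(a) *If $H^i(\mathcal F(-jL))=0$ for $0\le j\le n+1$ and $i\notin\{j-1,j\}$, then $\operatorname{Res}_A^r$ has a formula as in Theorem 1.1(a).*

(b) *If $\mathcal F$ is Ulrich for $L$, then $\operatorname{Res}_A^r$ has both formulas of Theorem 1.1(b).*

*Proof.* The Chow complex of $\mathcal F$ has determinant $\operatorname{Res}_A^r$. Its term in degree $i-j$ contains $H^i(\mathcal F(-jL))\otimes\bigwedge^j\mathbb C^{n+1}$, and it is the sum of these spaces. Its differentials are linear in the minors of $(C_{i\alpha})$ of positive order. See [ES, Theorem 0.1 and §1] and [K1, §4]. In case (a) the complex has two terms, and the size of the matrix is at most the degree of its determinant.

In case (b) the Bézout formula is [ES, Theorem 0.3]. For the Sylvester formula, consider

$$H^0(\mathcal F)^{n+1}\to H^0(\mathcal F(L)),\qquad (g_i)\mapsto\textstyle\sum f_ig_i.$$

If $\operatorname{Res}_A(f)\ne0$, the $f_i$ define a finite map to $\mathbb P^n$. The direct image of $\mathcal F$ is trivial of rank $r\operatorname{Vol}(Q)$, so the displayed map is bijective. Its determinant is therefore a power of $\operatorname{Res}_A$, and comparing degrees gives the exponent $r$. ∎

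For $\theta\in\mathbb Q^n$, let $M_\theta$ be the rank one sheaf associated with the graded module

$$\bigoplus_{t\ge0}\mathbb C[(tQ+\theta)\cap\mathbb Z^n].$$

These are the conic modules; see [Br]. Their isomorphism classes are constant on the open chambers defined above. Fix a finite map $\pi:X_Q\to\mathbb P^n$ with $\pi^*\mathcal O(1)=\mathcal O(L)$.

**Lemma 2.2.** *Each $\pi_*M_\theta$ is a sum of line bundles $\mathcal O(-a)$ with $0\le a\le n$. Moreover,*

$$\sum_{\text{chambers }\sigma}\operatorname{vol}(\sigma)\,\chi(M_{\theta_\sigma}(tL))=\operatorname{vol}(Q)\,t^n,$$

*where $\theta_\sigma$ is any rational point in the interior of $\sigma$.*

*Proof.* If $e\theta\in\mathbb Z^n$, the module is a direct summand of the Ehrhart ring of $Q$ for the lattice $\frac1e\mathbb Z^n$. That ring is Cohen–Macaulay by Hochster's theorem, so it is free over the coordinate ring of $\mathbb P^n$. Its generators have degree at most $n$, since the $h^*$-polynomial of a lattice polytope has degree at most $n$.

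For the formula, integrate $\#\big((tQ+\theta)\cap\mathbb Z^n\big)$ over $\theta\in[0,1)^n$. ∎

Finally, multiplication by $k$ on the lattice gives the toric Frobenius $\phi_k:X_Q\to X_Q$. It is finite of degree $k^n$, and $\phi_k^*L\sim kL$.

## 3. The Construction

Let $X$ be an integral projective variety of dimension $n$. Let $\pi:X\to\mathbb P^n$ be a finite map, with $\pi^*\mathcal O(1)=\mathcal O(L)$. We write $M(t)$ for $M(tL)$.

Put $Z=(\mathbb P^1)^n$ and define $q:Z\to\mathbb P^n$ by

$$\sum_{i=0}^n z_iu^iv^{n-i}=\prod_{l=1}^n(x_lu+y_lv).$$

This map is finite and flat of degree $n!$, and $q^*\mathcal O(1)=\mathcal O(1,\dots,1)$. Let $Y=X\times_{\mathbb P^n}Z$, with projection $\rho:Y\to X$.

For $c\in\mathbb Z^n$ set

$$\mathcal O[c]=\mathcal O_Z(c_1-1,\dots,c_n-1),\qquad V[c]=q^*V\otimes\mathcal O[c],\qquad M[c]=\rho^*M\otimes\mathcal O[c].$$

Here $V$ is a sheaf on $\mathbb P^n$ and $M$ is a sheaf on $X$. Then $H^i(Y,M[c])=H^i(Z,(\pi_*M)[c])$. For a number $t$, the vector $c+t$ is obtained by adding $t$ to every entry.

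Call a vector bundle $V$ on $\mathbb P^n$ *$m$-bounded* if $V(m)$ and $V^\vee(m)$ are $0$-regular. Call a finite family of nonzero torsion-free sheaves $M_i$ on $X$ *$m$-tame* if it satisfies two conditions:

1. Each $\pi_*M_i$ is an $m$-bounded vector bundle.
2. For all $i,i'$, the space $\operatorname{Hom}(M_i,M_{i'}(m))$ spans the generic stalk of $\mathcal Hom(M_i,M_{i'}(m))$ over the function field of $\mathbb P^n$.

Fix a rational number $\varepsilon>0$, sufficiently small in terms of $n$ alone. Put

$$b=(n+\varepsilon,\ 1+\varepsilon,\ \dots,\ n-1+\varepsilon),\qquad \mathcal B=\{a\in\mathbb R^n:\ |a_l-(l-\varepsilon)|<\varepsilon^{3/2}\text{ for all }l\}.$$

**Theorem 3.1.** *Let $m\ge1$. Let $k$ be even, with $k\varepsilon\in\mathbb Z$, and sufficiently large in terms of $n$ and $m$. Then there is an integer $p=p(n,m,k)$ with the following property.*

*Let $D$ be a Cartier divisor on $X$ and put $H=kL+D$. Let $(M_i)$ be a family such that $(M_i(-jD))_i$ is $m$-tame for each $j=1,\dots,n$. Let $a_i\in\mathcal B\cap\frac1k\mathbb Z^n$. Then, in general coordinates on $\mathbb P^n$, a general extension*

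$$0\to\bigoplus_iM_i[ka_i]^{\oplus p}\to\mathcal F\to\bigoplus_iM_i[kb]^{\oplus p}\to0$$

*on $Y$ has the property that, for $1\le j\le n$, the sheaf $\mathcal F(-jH)$ has cohomology in at most one degree.*

We prove this in Section 6. To obtain an Ulrich sheaf, it remains to make $n$ Euler characteristics vanish.

For a polynomial $G$ of degree at most $n$, let $\widehat G\in\mathbb R[x]/(x^{n+1})$ be the series such that $G(t)$ is the coefficient of $x^n$ in $\widehat G(x)e^{tx}$. Put

$$P_a(t)=\prod_l(t+a_l),\qquad U(t)=\prod_{l=1}^n(t+l),\qquad \omega=\widehat U.$$

Let $h$ be the hyperplane class of $\mathbb P^n$, and let $T(h)$ be the Todd class. Since $q_*\mathcal O[c]$ has Hilbert polynomial $P_c$, we have

$$\operatorname{ch}q_*\mathcal O[ka]=\widehat P_a(kh)/T(h).\tag{1}$$

We have $2U(t)-P_b(t)=U(t-\varepsilon)+O(\varepsilon^2)$. So $2U-P_b=P_{a^*}$ for some $a^*\in\mathcal B$. Near $a^*$, the map $a\mapsto P_a$ is a local homeomorphism onto the monic polynomials. Hence we can choose a set $\mathcal A$ of $n+1$ rational points of $\mathcal B$ such that $P_{a^*}$ is interior to the simplex with vertices $P_a$, $a\in\mathcal A$.

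The series $\widehat P_a+\widehat P_b$, for $a\in\mathcal A$, then form a basis. The open cone $\mathcal C$ that they span contains $\omega$ and depends only on $n$.

**Corollary 3.2.** *Given $m$ and rational series $g_1,\dots,g_s\in\mathcal C$, there are integers $k$ and $R$, with $k$ as large as we like, having the following property.*

*Let $H=kL+D$, and let $(M_i(-jD))_{1\le i\le s}$ be $m$-tame for $j=1,\dots,n$. Let $\xi_i\in K(\mathbb P^n)_{\mathbb Q}$ have Chern character $g_i(kh)$. Suppose that*

$$\sum_i\chi\big(M_i(-jH)\otimes\pi^*\xi_i\big)=0\qquad(1\le j\le n).$$

*Then there is a sheaf $\mathcal E$ on $X$ of rank $R\sum_i g_i(0)\operatorname{rk}M_i$ with $H^\bullet(\mathcal E(-jH))=0$ for $1\le j\le n$. It is locally free if all the $M_i$ are.*

*Proof.* Take $k$ large and divisible enough that Theorem 3.1 applies, $k\mathcal A\subset\mathbb Z^n$, and every $g_i(x)T(x/k)$ lies in $\mathcal C$. Write

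$$g_i(x)T(x/k)=\frac1W\sum_{a\in\mathcal A}w_{ia}(\widehat P_a+\widehat P_b)$$

with positive integers $W$ and $w_{ia}$. Apply Theorem 3.1 to the list in which the pair $(M_i,a)$ occurs $w_{ia}$ times.

By (1), the sheaf $\mathcal E=\rho_*\mathcal F$ has class $pW\sum_i[M_i]\cdot\pi^*\xi_i$. Thus $\chi(\mathcal E(-jH))=0$ for $1\le j\le n$. The cohomology lies in at most one degree, so it vanishes. Take $R=pW$. ∎

## 4. Formulas for the Resultant

*Proof of Theorem 1.1(a).* Let $k=\lceil n/2\rceil$ and $c=(2k,3k,\dots,(n+1)k)$. On $X_Q$ put $\mathcal F=\phi_{k*}\rho_*\mathcal O_{X_Q}[c]$. This sheaf has rank $n!\,k^n$.

By Lemma 2.2, $H^i(\mathcal F(-jL))$ is a sum of groups $H^i(Z,\mathcal O[c-jk-a])$ with $0\le a\le n$. The $l$-th entry of $c-jk-a$ is $k(l-j)+(k-a)$, and $|k-a|\le k$. So this entry is nonnegative for $l>j$ and nonpositive for $l<j$.

If some entry is zero, there is no cohomology. Otherwise the cohomology lies in the degree that counts the negative entries, which is $j-1$ or $j$. Lemma 2.1(a) applies. ∎

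*Proof of Theorem 1.1(b).* Let $M$ be the direct sum, over all chambers $\sigma$, of $N(Q)\operatorname{vol}(\sigma)$ copies of $M_{\theta_\sigma}$. It has rank $N(Q)$.

By Lemma 2.2, $\pi_*M$ is $n$-bounded. The sheaf $M_{\theta'-\theta}$ multiplies $M_\theta$ into $M_{\theta'}$, and $\pi_*M_{\theta'-\theta}(n)$ is globally generated. Hence $M$ is $n$-tame.

Lemma 2.2 also shows that, for every $\xi\in K(\mathbb P^n)_{\mathbb Q}$,

$$\chi(M\otimes\pi^*\xi)=N(Q)\operatorname{Vol}(Q)\int_{\mathbb P^n}\operatorname{ch}\xi.$$

Indeed, this holds for the classes $\mathcal O(t)$, and they span.

Apply Corollary 3.2 with $D=0$, $s=1$ and $g_1=\omega$. Its hypothesis holds because $\int\omega(kh)e^{-jkh}=k^nU(-j)=0$. We obtain an Ulrich sheaf $\mathcal E$ for $kL$, of rank $R\,n!\,N(Q)$, where $k$ and $R$ depend only on $n$. Then $\phi_{k*}\mathcal E$ is Ulrich for $L$. Lemma 2.1(b) applies with $s(n)=k^nR\,n!$. ∎

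Khetan also asked about mixed systems. For $n\ge3$ the exponent cannot be bounded, even for dense forms.

**Proposition 4.1.** *Let $\operatorname{Res}$ be the resultant of one form of degree $d$ and $n$ linear forms in $n+1$ variables. Suppose that $\operatorname{Res}^r$ is the determinant of a matrix whose entries have degree at most $e$ and no constant term. Then*

$$r^2(nd+1)^2\binom{n+e}{n}\ge\binom{n+d}{n}.$$

*For fixed $n\ge3$ and fixed $e$, the exponent $r$ therefore grows at least like $d^{n/2-1}$.*

*Proof.* The resultant has degree $nd+1$, so the matrix has size $S\le r(nd+1)$. Specialize the linear forms to $x_i-t_ix_0$, and specialize the remaining form to the homogenization of an arbitrary polynomial $g$ of degree at most $d$. Then $g(t)^r$ is, up to sign, the determinant of an $S\times S$ matrix with entries of degree at most $e$ in $t$.

These matrices have $S^2\binom{n+e}{n}$ parameters. The polynomials $g^r$ form a family of dimension $\binom{n+d}{n}$. ∎

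## 5. Smooth Varieties

Fix $n$ and $m$, and let $(X,L,D)$ range over the triples in Theorem 1.4. Let $\pi$ be a finite linear projection for $L$. Kodaira vanishing and Castelnuovo–Mumford regularity show that $K_X+(n+1)L+B$ is globally generated whenever $B$ is nef. It follows that $-K_X$ and $\pm D$ become globally generated after adding $(2m+n+1)L$.

Call a bundle $E$ *$\mu$-controlled* if $E(\mu)$ and $E^\vee(\mu)$ are globally generated. Consider the algebra

$$\mathcal R=\mathbb Q[c_1,\dots,c_n,h,D]/(\text{terms of degree}>n).$$

We evaluate its elements on the Chern classes of $X$ and on the classes of $L$ and $D$. Call $w\in\mathcal R$ *realized* if there is a single $\mu$ such that, for every triple, $w$ is the Chern character of a $\mu$-controlled bundle.

**Lemma 5.1.** *Every $w\in\mathcal R$ with positive constant term has a positive integer multiple that is realized.*

*Proof.* Sums and products of realized elements are realized. The elements $e^{\pm h}$ and $e^{\pm D}$ are realized. So are the $\operatorname{ch}\bigwedge^i\Omega_X$, because $\Omega_X(2)$ is globally generated and $T_X=\bigwedge^{n-1}\Omega_X(-K_X)$.

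These elements generate $\mathcal R$ as a $\mathbb Q$-algebra. So there are realized elements $w_1,\dots,w_s$ that span $\mathcal R$ as a vector space. Let $E_i$ realize $w_i$, with rank $r_i$ and with a common bound $\mu$.

For $t>n$, a general map $\mathcal O(-\mu)^{tr_i-n}\to E_i^{t}$ is the inclusion of a subbundle, and a general map $\mathcal O(-\mu)^{tr_i+n}\to E_i^t$ is surjective. In both cases this is because degeneracy has expected codimension $n+1$. The cokernel of the first map and the kernel of the second have rank $n$. Their Chern characters are

$$ne^{-\mu h}\pm t\,(w_i-r_ie^{-\mu h}).$$

Both bundles are controlled, with a bound independent of the triple. Indeed, if $E'$ is either of them, then $\det E'$ is controlled, and one of $E'$, $E'^\vee$ is a quotient of a controlled bundle. The other is handled by the isomorphism $E'^\vee\cong\bigwedge^{n-1}E'\otimes(\det E')^{-1}$.

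The positive rational multiples of realized elements form a convex cone. We have shown that it contains the whole rational line through $e^{-\mu h}$ in each direction $w_i-r_ie^{-\mu h}$. These directions span the elements with constant term zero. So the cone contains every element with constant term $1$. ∎

**Lemma 5.2.** *A family of $\mu$-controlled bundles of rank at most $r$ is $m'$-tame, where $m'$ depends only on $n,m,\mu,r$.*

*Proof.* Griffiths' vanishing theorem states that $H^i(K_X\otimes G\otimes\det G\otimes B)=0$ for $i>0$, when $G$ is globally generated and $B$ is ample [La, §7.3]. Apply it with $G=E(\mu)$, where $E$ is $\mu$-controlled of rank at most $r$. It gives $H^i(E(t))=0$ for $i>0$ and $t>m+\mu+2r\mu$.

The same argument applies to the controlled bundles $E^\vee(K_X)$ and $\mathcal Hom(E,E')$. Since $(\pi_*E)^\vee=\pi_*(E^\vee(K_X))(n+1)$, this gives the first condition of tameness. It also shows that $\pi_*\mathcal Hom(E,E')(m')$ is globally generated, which gives the second. ∎

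*Proof of Theorem 1.4.* Expand

$$\omega(x+D)=\omega(x)+\sum_{s=1}^nD^s\omega_s(x).$$

Choose an integer $\Lambda$, depending only on $n$, such that all the series $g_{s,\pm}=\omega\pm\omega_s/\Lambda$ lie in $\mathcal C$. By Lemma 5.1 there are controlled bundles $M_{s,\pm}$, of a common rank $r_0$, such that

$$\operatorname{ch}(M_{s,\pm})\operatorname{td}(X)=r_0\,(1\pm n\Lambda D^s).$$

By Lemma 5.2, the families $(M_{s,\pm}(-jD))$ are $m'$-tame for $1\le j\le n$. Both $r_0$ and $m'$ depend only on $n$ and $m$.

Now choose $k\ge2m+n+2$ by Corollary 3.2, applied with $m'$ and the series $g_{s,\pm}$. Then $H=kL+D$ is very ample. We have

$$\sum_{s,\pm}(1\pm n\Lambda D^s)\,g_{s,\pm}(kh)=2n\,\omega(kh+D)=2n\,\omega(H).$$

By Riemann–Roch, the sum in Corollary 3.2 therefore equals

$$2nr_0\int_X\omega(H)e^{-jH}=2nr_0\,(H^n)\,U(-j)=0.$$

We obtain an Ulrich bundle whose rank depends only on $n$ and $m$.

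For the last assertion, write $d=kd'+d''$ with $0\le d''<k\le d'$. Apply what we have proved to $d'L$ and $D=d''L$. ∎

*Proof of Theorem 1.3.* Take $k$ and $r$ from Theorem 1.4 with $m=1$. The group $\operatorname{Pic}(X)/k\operatorname{Pic}(X)$ is finite. Let $D_1,\dots,D_s$ represent its elements, and let $L'$ be very ample.

Choose $L_0$ so that $L_0-K_X-(n+2)L'$ and all the $L_0\pm D_i$ are nef. Choose $H_0$ so that all the $H_0-kL_0-D_i$ are nef.

If $H-H_0$ is nef, write $H\sim kL+D_i$. Then $L-L_0$ is nef. Hence $L$ is very ample, and $L-K_X$ and $L\pm D_i$ are nef. Theorem 1.4 applies. ∎

## 6. The Map $\Delta_\varphi$

We now prove Theorem 3.1, by showing that a connecting map $\Delta_\varphi$ has maximal rank. The idea is that a kernel vector generates more than half of an auxiliary space, while a cokernel vector generates more than half of its dual. These two subspaces must be orthogonal, which is impossible.

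Throughout, $o(1)$ denotes a quantity that tends to zero as $k\to\infty$, uniformly once $n$ and $m$ are fixed. The *density* of a subspace is its dimension divided by that of the ambient space. For a tuple $v$ of vectors, $\langle v\rangle$ denotes the span of its entries.

Suppose that $c\in\mathbb Z^n$ has no zero entry. Then $\mathcal O[c]$ has a single nonzero cohomology group $H[c]$, in the degree that counts the negative entries of $c$. It has a basis of Laurent monomials $t^i$, where $t_l=x_l/y_l$ and $i\in\prod_lI(c_l)$. Here

$$I(c_l)=[0,c_l-1]\ \text{ if }c_l>0,\qquad I(c_l)=[c_l,-1]\ \text{ if }c_l<0.$$

Call a pair $(c,c')$ of such vectors *increasing* if, for each $l$, one of the following holds:

- $c_l$ and $c_l'$ have the same sign, and $c'_l\ge c_l$;
- $c_l>0>c'_l$.

For an increasing pair put $\Psi(c,c')=H^\bullet(Z,\mathcal O(c'-c))$. The cup product $\Psi(c,c')\otimes H[c]\to H[c']$ multiplies monomials, up to sign, and discards those that fall outside the range. We use the same notions for products of fewer than $n$ projective lines.

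**Lemma 6.1.** *Let $(c,c')$ be increasing, and let $G\subset H[c]\otimes\mathbb K$ have density $x$, where $\mathbb K$ is any field containing $\mathbb C$. Then $\Psi(c,c')G$ has density at least $x$.*

*Suppose in addition that $0<\gamma_0\le1$, and that $c'_l-c_l\ge\gamma_0|c'_l|$ whenever $c_l$ and $c'_l$ have the same sign. Then the density is at least $x+\frac{\gamma_0}{n}x(1-x)$.*

The proof is combinatorial and is given at the end of the section.

**Lemma 6.2.** *Let $V$ be $m$-bounded, and suppose that $|c_l|\ge\varepsilon k/2$ for all $l$, with $k$ large. Then $V[c]$ has a single nonzero cohomology group $H(V[c])$, in the same degree as $\mathcal O[c]$, and*

$$\dim H(V[c])=(1+o(1))\operatorname{rk}V\cdot\prod_l|c_l|.$$

*Moreover, there is an exact sequence*

$$0\to V\to\mathcal O(m)^{r_0}\xrightarrow{\ \kappa\ }\mathcal O(m+1)^{r_1}\to\cdots\to\mathcal O(m+n)^{r_n}\to0,\tag{2}$$

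*and $H(V[c])$ is the kernel of $\kappa:H[c+m]^{r_0}\to H[c+m+1]^{r_1}$.*

*Proof.* A $0$-regular bundle has a linear resolution of length at most $n$. Dualizing the resolution of $V^\vee(m)$ gives (2). The resolution of $V(m)$ resolves $V$ on the left by sums of $\mathcal O(-m),\dots,\mathcal O(-m-n)$. After pulling back and twisting by $\mathcal O[c]$, all terms of both resolutions have cohomology in the same degree. This proves the concentration in one degree and the description as a kernel.

A general projection of the inclusion in (2) embeds $V$ in $\mathcal O(m)^{\operatorname{rk}V}$. So $\chi(V(t))=h^0(V(t))=O(\operatorname{rk}V)$ for $m\le t\le m+n$. Hence $[V]=\sum_{s=0}^n\lambda_s[\mathcal O(s)]$, with $\lambda_s=O(\operatorname{rk}V)$ and $\sum\lambda_s=\operatorname{rk}V$. The estimate follows from $\chi(V[c])=\sum_s\lambda_s\prod_l(c_l+s)$. ∎

Call an increasing pair $(c,c')$ a *step* if all its entries have absolute value in $[\varepsilon k/2,(n+1)k]$, and $c'_l-c_l\ge k/4$ whenever the two signs agree.

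Let $\ell$ be the line $z_2=\dots=z_n=0$, with function field $\mathbb F=\mathbb C(t)$. Write $V_{\mathbb F}$ for the fiber of $V$ at the generic point of $\ell$. Call a subspace $\mathfrak E\subset\operatorname{Hom}(V,V'(m))$ *full* if $V_{\mathbb F}$ and $V'_{\mathbb F}$ are vector spaces over a finite extension $\mathbb K$ of $\mathbb F$, and the $\mathbb F$-span of $\mathfrak E$ is $\operatorname{Hom}_{\mathbb K}(V_{\mathbb F},V'_{\mathbb F})$. The transposes of the maps in a full subspace again form a full subspace.

**Proposition 6.3.** *Let $k$ be large, and let $(c,c')$ and $(c,c'')$ be steps. Suppose that*

$$\prod|c_l|\le(1+\varepsilon^{1/3})\prod|c'_l|,$$

*and that some index $*$ satisfies*

$$0<c_*\le2\varepsilon k,\qquad |c'_*|\ge k/4,\qquad c''_*>0.$$

*Then there is $p_0=p_0(n,m,k)$ such that the following holds for every multiple $p$ of $p_0$.*

*For all nonzero $m$-bounded bundles $V,V'$ and every full $\mathfrak E\subset\operatorname{Hom}(V,V'(m))$, there is a $p\times p$ matrix $\varphi$ over $\Psi(c,c')$ such that, for every nonzero $v\in H(V[c])^p$ with $\varphi v=0$, the subspace*

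$$\Psi(c+m,c'')\cdot\mathfrak E\cdot\langle v\rangle\ \subset\ H(V'[c''])$$

*has density greater than $1/2$.*

*Proof.* **Choice of the matrix.** Separate the factor $*$ from the others:

$$H[c+m]=S\otimes P,\qquad H[c'+m]=S'\otimes P',\qquad \Psi(c,c')=\Psi^\circ\otimes\Psi^*.$$

Here $P$, $P'$ and $\Psi^*$ belong to the factor $*$. Let $\nu=\lfloor\dim P'/\dim P\rfloor$. There are monomials $\xi_1,\dots,\xi_\nu\in\Psi^*$ that shift the basis of $P$ onto disjoint subsets of the basis of $P'$.

Put $\gamma=1/(4n(n+2))$. Since $|c'_*|/c_*\ge1/(8\varepsilon)$, the hypothesis on the products gives

$$\dim S\le\frac{1+\varepsilon^{1/3}+o(1)}{1-8\varepsilon}\,\nu\dim S'\le\Big(1+\frac\gamma{16}\Big)\nu\dim S'.$$

Write $p=\nu p'$. Let $\psi$ be a general $p\times p'$ matrix over $\Psi^\circ$, viewed as a map $S^{p'}\to S'^{\,p}$. We claim that, for large $p'$,

$$0\ne u\in\ker\psi\quad\Longrightarrow\quad\langle u\rangle\text{ has density greater than }7/8.\tag{3}$$

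The vectors $u$ with $\dim\langle u\rangle=s$ form a variety of dimension at most $s(p'+\dim S)$. For such a vector, $\psi u=0$ imposes $p\dim\Psi^\circ\langle u\rangle$ linear conditions on $\psi$. If $0<s\le\frac78\dim S$, Lemma 6.1 shows that the number of conditions is at least

$$p\Big(1+\frac\gamma8\Big)s\,\frac{\dim S'}{\dim S}\ \ge\ sp'\,\frac{1+\gamma/8}{1+\gamma/16}.$$

This exceeds $s(p'+\dim S)$ for large $p'$, which proves (3). There are only finitely many steps for a given $k$, so one $p_0$ serves for all of them. By the Nullstellensatz, (3) also holds over every extension field of $\mathbb C$.

Let $\varphi=(\xi_1\psi\,|\cdots|\,\xi_\nu\psi)$. Its kernel on $H[c+m]^p$ is $(\ker\psi\otimes P)^\nu$.

**Degeneration.** Use (2) for $V$ and for $V'$. Since $V^\vee(m)$ is $0$-regular, each $\theta\in\mathfrak E$ extends to a matrix $\tilde\theta:\mathcal O(m)^{r_0}\to\mathcal O(2m)^{r'_0}$ of forms of degree $m$.

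In the definition of $q$, replace $x_l$ by $\lambda x_l$ for every $l\ne*$. A form $g$ of degree $d$ on $\mathbb P^n$ then pulls back to a form $g_\lambda$ on $Z$ that is polynomial in $\lambda$. At $\lambda=0$ we have

$$g_0=y^d\,\bar g(x_*,y_*),\qquad\text{where }y=\prod_{l\ne*}y_l\text{ and }\bar g=g|_\ell.$$

For $v\in(H[c+m]^{r_0})^p$, let $W_\lambda(v)$ be the span of the subspaces $\Psi(c+m,c'')\,\tilde\theta_\lambda\langle v\rangle$, for $\theta\in\mathfrak E$. Consider the pairs $(\lambda,[v])$ that satisfy

$$\kappa_\lambda v=0,\qquad\varphi v=0,\qquad\dim W_\lambda(v)\le\tfrac12\dim H(V'[c'']).$$

They form a closed subset of the product of $\mathbb A^1$ with a projective space, so their image in $\mathbb A^1$ is closed. We will show that the image misses $0$. It then misses some $\lambda\ne0$. For that $\lambda$ the substitution is an automorphism of $Z$, and transporting $\varphi$ by it proves the proposition.

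**The fiber at $\lambda=0$.** Let $v\ne0$ satisfy $\kappa_0v=0$ and $\varphi v=0$. Keep only one nonzero group of $p'$ entries of $v$, and identify $P$ with a space of polynomials in $t$. Then

$$0\ne v\in\ker\psi\otimes\mathbb F^{r_0}.$$

Let $S_1$ and $S''$ be the parts of $H[c+2m]$ and $H[c''+m]$ that belong to the factors $l\ne*$. Multiplication $y^m:S\to S_1$ has a kernel of density $o(1)$, and $\dim S_1=(1+o(1))\dim S$. By (3), $y^m$ is therefore injective on $\ker\psi$. Moreover, over any extension field, the entries of a nonzero element of $y^m\ker\psi$ span a subspace of density greater than $3/4$.

Put $v'=y^mv$, which is nonzero. Since $\kappa_0=y\bar\kappa$, we have $\bar\kappa v'=0$. The sequence (2) is locally split, so it stays exact on $\ell$. Hence

$$v'\in(y^m\ker\psi)\otimes V_{\mathbb F},\qquad\text{and}\qquad\tilde\theta_0v=\theta v'\ \text{ for }\theta\in\mathfrak E.$$

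Choose a $\mathbb K$-linear map $\sigma:V_{\mathbb F}\to\mathbb K$ with $\sigma(v')\ne0$. The entries of $\sigma(v')$ span a $\mathbb K$-subspace $G_1\subset S_1\otimes\mathbb K$ of density greater than $3/4$.

Because $\mathfrak E$ is full, its $\mathbb F$-span contains the map $\sigma(\cdot)\,e$ for every $e\in V'_{\mathbb F}$. So the entries of the tuples $\theta v'$ span an $\mathbb F$-space containing $G_1\otimes_{\mathbb K}V'_{\mathbb F}$.

Now multiply by the monomials of $\Psi(c+m,c'')$ in the factors $l\ne*$. By Lemma 6.1, the products include at least $\frac34\dim S''\cdot\operatorname{rk}V'$ vectors that are linearly independent over $\mathbb F$. Multiply these by $1,t,\dots,t^{c''_*-c_*-m}$. The results lie in $W_0(v)$ and are linearly independent over $\mathbb C$.

Since $c_*\le8\varepsilon c''_*$, we obtain

$$\dim W_0(v)\ge\tfrac34\,(1-8\varepsilon-o(1))\operatorname{rk}V'\cdot\prod|c''_l|.$$

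By Lemma 6.2, this exceeds $\frac12\dim H(V'[c''])$. ∎

*Proof of Theorem 3.1.* Choose the coordinates on $\mathbb P^n$ so that $\ell$ is a general line. By Bertini's theorem, the fiber of $\pi$ over the generic point of $\ell$ is the spectrum of a field $\mathbb K$. Tameness then shows that all the spaces $\operatorname{Hom}(M_i,M_{i'}(m))$ are full.

Put

$$\Phi=\operatorname{Ext}^1_Y\Big(\bigoplus M_i[kb],\ \bigoplus M_i[ka_i]\Big).$$

The extensions in the theorem are given by $p\times p$ matrices $\varphi$ over $\Phi$. These form a vector space, so we may treat each $j$ separately. Fix $j$ and put

$$V_i=\pi_*(M_i(-jD)),\qquad c=k(b-j),\qquad c'_i=k(a_i-j).$$

The vector $c$ has $j-1$ negative entries, and each $c_i'$ has $j$. By Lemma 6.2, the cohomology of $\mathcal F(-jH)$ consists of the kernel and the cokernel of the connecting map

$$\Delta_\varphi:\ \bigoplus_iH(V_i[c])^p\longrightarrow\bigoplus_iH(V_i[c'_i])^p.$$

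This map is linear in $\varphi$. We must show that it has maximal rank for general $\varphi$.

Define an intermediate vector $c''$ by

$$c''_l=(l-\tfrac12-j)k\quad(l\ge2),\qquad c''_1=\begin{cases}-nk&\text{if }j<n,\\ \ \ nk&\text{if }j=n.\end{cases}$$

The pairs $(c,c'_i)$, $(c,c'')$, $(-c'_i,-c)$ and $(-c'_i,-c'')$ are all steps. The absolute values of the entries of $c$ have product

$$\varepsilon k^n(j-1)!\,(n-j)!\,(1+O(\varepsilon^{1/2})),$$

and the same is true of each $c'_i$. Proposition 6.3 therefore applies to two triples:

- to $(c,c'_i,c'')$, with $*=j+1$ if $j<n$ and $*=1$ if $j=n$;
- to $(-c'_i,-c,-c'')$, with $*=j$.

By Serre duality, $H(V^\vee[-c])$ is dual to $H(V[c])$. Let $\Gamma=H(V_1[c''])$, and take $p$ to be a multiple of $p_0$. We claim that a general $\varphi$ has the following two properties.

(i) Every nonzero $v\in\ker\Delta_\varphi$ has a block $v_i$ such that
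$$\Psi(c+m,c'')\cdot\operatorname{Hom}(M_i,M_1(m))\cdot\langle v_i\rangle\subset\Gamma$$
has density greater than $1/2$.

(ii) Every nonzero $w\in\ker\Delta_\varphi^{\mathsf T}$ has a block $w_{i'}$ such that
$$\Psi(c''+m,c'_{i'})\cdot\operatorname{Hom}(M_1,M_{i'}(m))^{\mathsf T}\cdot\langle w_{i'}\rangle\subset\Gamma^*$$
has density greater than $1/2$.

The vectors that violate the conclusion of (i) form a closed cone, so (i) is an open condition on $\varphi$. It holds for the block diagonal matrix whose blocks are supplied by Proposition 6.3. The same argument, applied to the bundles $V_i^\vee$, gives (ii).

Choose $\varphi$ satisfying (i) and (ii), with the rank of $\Delta_\varphi$ as large as possible. Suppose that both kernels are nonzero, and pick $v$ and $w$ in them. Then $w(\Delta_{\varphi'}v)=0$ for every $\varphi'$. Otherwise $\Delta_{\varphi+\tau\varphi'}$ would have larger rank for small $\tau\ne0$.

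Take for $\varphi'$ a matrix whose only nonzero entry is the composite $\xi'\theta'\xi\theta$, where

$$\theta\in\operatorname{Hom}(M_i,M_1(m)),\quad\xi\in\Psi(c+m,c''),\quad\theta'\in\operatorname{Hom}(M_1,M_{i'}(m)),\quad\xi'\in\Psi(c''+m,c'_{i'}).$$

One of $\xi,\xi'$ has cohomological degree $1$ and the other has degree $0$, so the composite does lie in $\Phi$. Letting the position of the entry and its four factors vary, we find that the subspaces in (i) and (ii) are orthogonal. This is impossible, since each has density greater than $1/2$. ∎

It remains to prove the combinatorial lemma.

*Proof of Lemma 6.1.* Order the monomials lexicographically, and let $J$ be the set of leading exponents of $G$. Suppose that $i\in J$, that $t^\beta\in\Psi(c,c')$, and that $i+\beta$ is in the range for $H[c']$. Then $i+\beta$ is a leading exponent of $\Psi(c,c')G$. So it suffices to bound from below the density $x'$ of the set $J'$ of all such sums.

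First take a single factor and $J\ne\emptyset$. Put $e=c'-c$.

- If $c>0>c'$, then $J'=I(c')$.
- If $c,c'>0$, then $|J'|\ge|J|+e$. Hence $x'\ge x+(1-x)e/|c'|$.
- If $c,c'<0$, let $J''=I(c')\setminus J'$. The set $J''-[0,e]$ lies in $I(c)$ and misses $J$. If $J''\ne\emptyset$, this set has at least $|J''|+e$ elements, so $|J'|\ge|J|$. Hence either $x'=1$ or $x'\ge x+xe/|c'|$.

In every case $x'\ge x$. Under the additional hypothesis, $x'\ge x+\gamma_0x(1-x)$.

In a product we can enlarge $J$ one direction at a time, in any order, and the density never decreases. This proves the first assertion.

For the second, begin with direction $l$. The density increases by at least $\gamma_0\,\mathbb E\operatorname{Var}_l$, where $\operatorname{Var}_l$ is the variance of the indicator function of $J$ along a line in that direction. The Efron–Stein inequality [EfS] gives

$$\sum_l\mathbb E\operatorname{Var}_l\ge x(1-x).$$

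So for some $l$ the increase is at least $\frac{\gamma_0}{n}x(1-x)$. ∎

## 7. Future Work

We do not know whether the factor $N(Q)$ in Theorem 1.1(b) can be removed. It enters only through the Euler characteristics. It would be enough to find tame sheaves of bounded rank on $X_Q$ whose Hilbert polynomials add up to a multiple of $t^n$.

The proofs make no attempt to keep $r(n)$ and $s(n)$ small. The true value of $r(n)$ is a multiple of $n!$, and it would be interesting to determine its growth.

Finally, our Sylvester matrices depend on a general extension class. A combinatorial choice of this class would give entries as explicit as Khetan's in two variables.
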